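\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,booktabs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathsf P}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\dist}{dist}

\title{Three-Prover Proofs with Polynomially Small Error\\ and the Hardness of Routing in Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum edge-disjoint and node-disjoint paths problems (\textsc{MaxEDP}, \textsc{MaxNDP}) can be approximated within $\mathcal O(\sqrt n)$, but in undirected graphs no polynomial factor is known to be $\mathsf{NP}$-hard. The known lower bounds come from proof systems with few provers. A basic obstacle to improving them is that no such system for $\mathsf{NP}$ was known to have both polynomial size and polynomially small error. The Sliding Scale Conjecture of Bellare, Goldwasser, Lund and Russell (STOC 1993) asserts that one exists, even with a single round.

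We prove the version of this conjecture in which the verifier may use many rounds.
\begin{itemize}
\item Every language in $\mathsf{NP}$ has an interactive proof with three provers, $\mathcal O(\log n)$ random bits, $\mathcal O(\log n)$ bits of communication in total, perfect completeness, and error $1/n$.
\item The main ingredient is a low-degree test with logarithmic randomness and polynomially small error. Its analysis uses differential equations and relies on no earlier low-degree test.
\item It follows that routing a maximum number of three-terminal nets in a \emph{tree} with switches is $\mathsf{NP}$-hard to approximate within a polynomial factor.
\end{itemize}
The one-round conjecture, and polynomial $\mathsf{NP}$-hardness for \textsc{MaxEDP} and \textsc{MaxNDP} themselves, remain open.
\end{abstract}

\section{Introduction}

In \textsc{MaxEDP} and \textsc{MaxNDP}, the input is an undirected graph with a list of terminal pairs, and one wants to connect as many pairs as possible by edge-disjoint or node-disjoint paths. Both problems have $\mathcal O(\sqrt n)$-approximation algorithms~\cite{CKS,KS}. When Fleszar, Mnich and Spoerhase~\cite{FMS} studied them on tree-like graphs, the best lower bound was polylogarithmic~\cite{ACGKTZ}, and they singled out this gap as the central question of the area.

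Chuzhoy, Kim and Nimavat~\cite{CKN} later ruled out a ratio of $2^{\mathcal O(\log^{1-\varepsilon}n)}$, unless $\mathsf{NP}$ has quasi-polynomial algorithms. Their reduction starts from a two-prover game and lowers its error by parallel repetition~\cite{Raz}. To reach error $1/n$ one needs $\Theta(\log n)$ repetitions, and each of them uses $\Theta(\log n)$ fresh random bits. The instance therefore has size $n^{\Theta(\log n)}$. The same loss occurs in many other reductions, and it is the subject of the following conjecture, which we state in its extreme case.

\begin{conjecture}[Sliding Scale Conjecture~\cite{BGLR}]\label{conj:ssc}
Every language in $\mathsf{NP}$ has a one-round proof system with a constant number of provers, $\mathcal O(\log n)$ random bits, answers of $\mathcal O(\log n)$ bits, perfect completeness, and error $1/n$.
\end{conjecture}

With these resources the smallest known error is $2^{-(\log n)^{1-\varepsilon}}$~\cite{DFKRS}. Error $1/n$ is known with $(\log\log n)^{\mathcal O(1)}$ queries in place of a constant number~\cite{DHK}.

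\subsection{Motivation and Contribution}

In the original model of multi-prover proofs~\cite{BGKW}, the verifier holds a conversation of many rounds with each prover. If the total communication and randomness are logarithmic, such a protocol is still an object of polynomial size, and so it can be used in reductions. Extra rounds do not obviously help, however. Sequential repetition also needs fresh random bits, and if these bits are recycled, then a prover learns about the next questions from the earlier ones. We know of no earlier bound for many rounds that is better than the bounds above.

Our main result is that Conjecture~\ref{conj:ssc} holds once the restriction to one round is dropped.

\begin{theorem}\label{thm:main}
\textsc{3SAT} has an interactive proof with three provers in which a polynomial-time verifier uses $\mathcal O(\log n)$ random bits and exchanges $\mathcal O(\log n)$ bits with the provers in total. If the formula is satisfiable, the provers can make the verifier accept with probability $1$. Otherwise it accepts with probability at most $1/n$.
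\end{theorem}

Unless $\mathsf P=\mathsf{NP}$, the error is optimal up to a polynomial. Indeed, an error below $2^{-r}$ with $r$ random bits is zero, and then it suffices to search for one accepting transcript. Under the same assumption one prover is not enough, since its best strategy can be computed by dynamic programming. Table~\ref{tab:results} gives a comparison with earlier work.

Our second result concerns routing. A \emph{net} in a tree is a set of terminals, and its \emph{route} is the smallest subtree containing them. Some nodes are \emph{switches}, which can join only two of their edges. A set of nets is \emph{feasible} if every switch has degree at most two in the union of their routes. Thus routes may share edges, but they may not diverge at a switch. While \textsc{MaxEDP} and \textsc{MaxNDP} are easy on trees~\cite{GVY,FMS}, this problem is very hard.

\begin{theorem}\label{thm:routing}
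There is a constant $c>0$ such that it is $\mathsf{NP}$-hard to approximate the maximum size of a feasible set of nets in a tree within a factor $N^c$, where $N$ is the input size. This holds even if every net has three terminals.
\end{theorem}

We do not obtain such a bound for \textsc{MaxEDP} or \textsc{MaxNDP}. The reduction of~\cite{CKN} needs a game with two provers and one round.

The proof of Theorem~\ref{thm:main} has three parts. The first is a low-degree test along a random walk (Sect.~\ref{sec:walk}). One prover sees the walk forwards and labels its points. Another sees it backwards and labels its lines. Only the starting point is expensive, and each further step uses few random bits. The labels contain many partial derivatives of the alleged polynomial. Since there are only polynomially many walks, all the labels that a prover can give satisfy common algebraic relations. We show that these relations can be differentiated. The resulting differential equations determine a global polynomial from a single label.

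The labels of this test are too long to be sent, so the provers only send hashes of them, and we apply the test again to verify the hashes. Every application shortens the labels almost exponentially, but they always stay longer than their hashes. The second part of the proof is a \emph{sorting test} (Sect.~\ref{sec:sort}), which ends this recursion after three levels. It verifies a long list of short labels without transmitting them, by testing the permutation that sorts the list.

The third part combines the two tests (Sect.~\ref{sec:protocol}). The provers who verify a hash must know its seed, and they could adapt their labels to it. The third prover prevents this by committing to the labels before learning the seeds.

\begin{table}[htb]
\centering
\begin{tabular}{lcccc}
\toprule
 & provers or queries & rounds & random bits & error\\
\midrule
Raz~\cite{Raz} & $2$ & $1$ & $\mathcal O(\log^2 n)$ & $1/n$\\
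Dinur et al.~\cite{DFKRS} & $\mathcal O(1)$ & $1$ & $\mathcal O(\log n)$ & $2^{-(\log n)^{1-\varepsilon}}$\\
Dinur, Harsha and Kindler~\cite{DHK} & $(\log\log n)^{\mathcal O(1)}$ & $1$ & $\mathcal O(\log n)$ & $1/n$\\
Theorem~\ref{thm:main} & $3$ & $\mathcal O(\log n)$ & $\mathcal O(\log n)$ & $1/n$\\
\bottomrule
\end{tabular}
\caption{Proof systems for $\mathsf{NP}$ with small error and short answers.}
\label{tab:results}
\end{table}

\medskip\noindent\textbf{Related Work.}
Low-degree tests with sub-constant error are due to Raz and Safra~\cite{RS} and to Arora and Sudan~\cite{ASu}. Moshkovitz~\cite{Mos17} reduced the error further by repetition, and proposed the derandomization of her test as a route to Conjecture~\ref{conj:ssc}; see also her survey~\cite{Mos19}. There are obstacles to derandomizing parallel repetition~\cite{FK,MRY}. Arnon, Chiesa and Yogev~\cite{ACY} study the conjecture for interactive oracle proofs, where the prover sends long messages. They obtain error $1/n$ with $\mathcal O(\log\log n)$ rounds and queries.

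Several of our tools come from elsewhere. Interpolating a differential equation and then solving it is the method used for multiplicity codes in~\cite{GW,Kop,KT}. Deducing that a gradient vanishes from many lines through a point is familiar from the joints problem~\cite{GK}. The cone size of a monomial was used for identity testing in~\cite{FGS}. We also use expander walks~\cite{IZ}, proof composition~\cite{ASa}, the usual arithmetization of \textsc{3SAT}~\cite{BFLS,BS}, dependent random choice~\cite{FS}, and decoding by sampling from the Fourier spectrum~\cite{Has}.

\section{Preliminaries}

Logarithms are binary. Throughout, $n$ is the size of the input formula and $\lambda=\lceil\log n\rceil$.

A verifier draws its coins uniformly from a finite set $\Omega$ and holds a separate conversation with each prover. Its messages may depend on the coins and on all earlier answers. A \emph{strategy} of a prover determines each answer from the messages that this prover has received so far. The \emph{cost} of a protocol is $\log|\Omega|$ plus the maximum total length of all messages. We may replace $\Omega$ by $\lceil\log|\Omega|\rceil$ fair bits, read as a number modulo $|\Omega|$. This at most doubles the probability of any event.

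Our soundness arguments refer to a fixed sequence of instances and strategies with $n\to\infty$, and inequalities are claimed for all large $n$. We call a probability, or an event of that probability, \emph{substantial} if it is $2^{-o(\lambda)}$.

We use the following standard facts; see~\cite{HLW} for (b) and~\cite{McD} for (c).

\begin{proposition}\label{prop:facts}
\begin{itemize}
\item[(a)] A nonzero polynomial of total degree at most $d$ over a field of size $q$ vanishes on at most a $d/q$ fraction of the points.
\item[(b)] For all $N$ and $b$ there is a $\Delta$-regular multigraph on $N$ vertices with $\Delta=2^{\mathcal O(b)}$, computable in time polynomial in $N\Delta$, in which any two vertex sets $V,V'$ are joined by at most $\Delta|V||V'|/N+2^{-b-1}\Delta\sqrt{|V||V'|}$ edges.
\item[(c)] If $\mathcal U\subseteq\{0,1\}^N$ has density $\rho$, then the expected Hamming distance from a uniform point to $\mathcal U$ is at most $\sqrt{N\ln(1/\rho)/2}$.
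\end{itemize}
\end{proposition}

A union bound over sets of indices gives the following.

\begin{observation}\label{obs:seq}
Suppose that $t$ events are decided one after another, and that each has probability at most $p\le1$ conditioned on everything before it. Then at least $k$ of them occur with probability at most $2^tp^k$.
\end{observation}

\noindent\textbf{Hashing.}
Consider binary strings of a fixed length $2^{\mathcal O(b)}$. We view a string as the coefficient vector of a polynomial over a field of size $2^{\mathcal O(b)}$. A \emph{seed} is a field element, and the \emph{hash} of the string is the value of the polynomial at the seed. We take the field so large that two distinct strings have equal hashes for at most a $2^{-b}$ fraction of the seeds. The next lemma says that a prover who gives the right hashes also knows the strings.

\begin{lemma}\label{lem:hash}
Let $b\to\infty$ and $Tb=\Theta(\lambda)$. Let the coins consist of $R$ and independent uniform seeds $K=(K_1,\dots,K_T)$. Suppose that the $e$-th answer of a prover is a function of $K_1,\dots,K_e$ and of some value $I_e(R)$. Let $a_1(R),\dots,a_T(R)$ be strings, and say that $e$ \emph{matches} if the $e$-th answer is the hash of $a_e(R)$ under $K_e$.

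Then for every substantial event $\mathcal E$ there are a value $K^0$ of $K$ and functions $\hat a_e$ such that the following holds with substantial probability over $R$. The pair $(R,K^0)$ lies in $\mathcal E$, and $\hat a_e(I_e(R))=a_e(R)$ for all but $o(T)$ of the indices $e$ that match.
\end{lemma}

\begin{proof}
Choose $\eta=o(1)$ with $2^{T-\eta^2Tb}\le\Pr[\mathcal E]/2$, and let $\theta=2^{-\eta b}$. Given $I_e(R)$ and $K_1,\dots,K_{e-1}$, the $e$-th answer is a function of $K_e$. Let $\mathcal L_e$ be the ordered list of all strings whose hash agrees with this function on at least a $\theta$ fraction of the seeds. The list has fewer than $k=\lceil2/\theta\rceil$ entries, since otherwise inclusion--exclusion gives $1\ge k\theta-\binom k22^{-b}>1$.

Fix $R$ and the earlier seeds. If $a_e\notin\mathcal L_e$, then $e$ matches with probability less than $\theta$. By Observation~\ref{obs:seq}, the probability that this happens for at least $\eta T$ indices is at most $\Pr[\mathcal E]/2$.

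Now choose a uniform position in $\{1,\dots,k\}$ independently for each $e$. With probability at least $k^{-T}=2^{-o(\lambda)}$, every $a_e$ that lies in its list is at the chosen position. By averaging, we can fix the positions and the seeds so that the probability over $R$ stays substantial. Let $\hat a_e$ be the entry of $\mathcal L_e$ at the chosen position, or a default string if there is none.
\end{proof}

\section{A Low-Degree Test along a Walk}\label{sec:walk}

In this section $B\to\infty$ is a parameter. We set
\[
b=\lceil\log^3B\rceil,\qquad t=\lceil B/b\rceil,\qquad \Lambda=B^2,\qquad \theta=2^{-b},
\]
and we let $\F$ be a field of prime order $q\in[2^{4b},2^{4b+1}]$. We work with $M=\mathcal O(B/b)$ variables and a degree bound $d\le2^{b+o(b)}$.

An \emph{identity system} has unknown polynomials $f_1,\dots,f_r$ over $\F$ of total degree at most $d$, where $r=\mathcal O(B)$. The unknown $f_\rho$ may use only the variables $x_l$ with $l$ in a prescribed set $X_\rho\subseteq\{1,\dots,M\}$. There is a constant number of polynomial equations
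\[
E\bigl(x,f_1(x),\dots,f_r(x)\bigr)=0,
\]
whose left-hand sides have degree at most $4d$ for every choice of the unknowns. A \emph{solution} satisfies all of them as polynomial identities.

\subsection{Test}

The \emph{cone size} of a multi-index $\alpha$ is $\cone(\alpha)=\prod_l(\alpha_l+1)$. This is the number of multi-indices $\beta$ with $\beta\le\alpha$ in every coordinate. We write $\mathbf e_l$ for the $l$-th unit vector, and note that $\cone(\alpha+\mathbf e_l)\le2\cone(\alpha)$. Let $\mathcal A_\rho$ be the set of multi-indices supported in $X_\rho$ with cone size less than $4\Lambda$. Each of them has at most $\log(4\Lambda)$ nonzero entries, so
\[
|\mathcal A_\rho|\le(4\Lambda M+1)^{\log(4\Lambda)}=2^{\mathcal O(\log^2B)}=2^{o(b)}.
\]

A \emph{point label} $y$ consists of a vector $y_\rho\in\F^{\mathcal A_\rho}$ for each $\rho$. A \emph{line label} $p$ consists of a univariate polynomial $p_{\rho,\alpha}(z)$ of degree at most $d$ for each $\rho$ and each $\alpha\in\mathcal A_\rho$. Both kinds of label have $2^{\mathcal O(b)}$ bits. A line label is \emph{valid for} $(u,v)\in\F^M\times\F^M$ if it obeys the chain rule
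\begin{equation}\label{eq:chain}
p'_{\rho,\alpha}=\sum_{l\in X_\rho}v_l\,p_{\rho,\alpha+\mathbf e_l}\qquad\text{whenever }\cone(\alpha)<2\Lambda,
\end{equation}
and if $E(u+zv,p_{1,0}(z),\dots,p_{r,0}(z))$ is the zero polynomial for every equation $E$.

Fix a graph on $\F^M$ as in Proposition~\ref{prop:facts}(b), and number the $\Delta$ edges at each vertex. A \emph{walk} starts at a uniform pair $(u_1,v_1)\in\F^M\times\F^M$ and makes $t$ steps. In step $j$ we draw a uniform edge number $g_j$ and a uniform $\tau_j\in\F$. Let $v_{j+1}$ be the other end of edge $g_j$ at $v_j$, let $g'_j$ be the number of this edge at $v_{j+1}$, and set
\[
u_{j+1}=u_j-\tau_jv_{j+1}.
\]
A walk uses $\mathcal O(B)$ random bits. Each step is a bijection between the tuples $(u_j,v_j,g_j,\tau_j)$ and the tuples $(u_{j+1},v_{j+1},g'_j,\tau_j)$. Hence the walk can equally be generated backwards, from a uniform pair $(u_{t+1},v_{t+1})$ and independent uniform values $\tau_t,g'_t,\dots,\tau_1,g'_1$.

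A \emph{forward strategy} gives, for each $j$, a point label $y^j$ as a function of $(u_1,v_1)$ and of $(g_i,\tau_i)$ for $i<j$. A \emph{backward strategy} gives a line label $p^j$ as a function of $(u_{t+1},v_{t+1})$ and of $(\tau_i,g'_i)$ for $i>j$. Step $j$ \emph{passes} if $p^j$ is valid for $(u_{j+1},v_{j+1})$ and $p^j(\tau_j)=y^j$.

Given a solution, every step passes with the \emph{honest labels}
\[
y^j_{\rho,\alpha}=\partial^\alpha f_\rho(u_j),\qquad p^j_{\rho,\alpha}(z)=\partial^\alpha f_\rho(u_{j+1}+zv_{j+1}).
\]

\subsection{Analysis}

Fix a forward strategy, and let $Y_\rho$ be the set of all values of $y^j_\rho$, over all steps and all walks. Then $|Y_\rho|\le2^{\mathcal O(B)}<2^\Lambda$. We will define a decoder $\Dec_\rho$ that maps a point $u$ and a vector in $Y_\rho$ to a polynomial of degree at most $d$ in the variables of $X_\rho$. We say that $(u,y)$ is \emph{explained} if the polynomials $\Dec_\rho(u,y_\rho)$ form a solution. Step $j$ is explained if $(u_j,y^j)$ is.

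\begin{theorem}\label{thm:walk}
There are decoders such that, for every backward strategy and every $\delta>0$, the probability that at least $\delta t$ steps pass without being explained is at most $2^{t+2-\delta tb/4}$. The decoder $\Dec_\rho$ depends only on $Y_\rho$, $X_\rho$ and the numerical parameters.
\end{theorem}

To define the decoder, we fix $\rho$ and omit it from the notation. Indices $l$ then range over $X_\rho$. We introduce a variable $\xi_\beta$ for every multi-index $\beta$, and we let $D_l$ be the derivation with $D_l\xi_\beta=\xi_{\beta+\mathbf e_l}$. These derivations commute and do not increase degrees. We write $D^\gamma=\prod_lD_l^{\gamma_l}$. For a multi-index $\alpha$, we define the weight $w_\alpha(\beta)=\sum_l\beta_l/(\alpha_l+1)$.

\begin{lemma}\label{lem:cone}
Let $Q$ be a nonconstant multilinear polynomial in the variables $\xi_\beta$ with $\beta\le\alpha$. Let $\xi_{\beta^*}$ be a variable of $Q$ for which $w_\alpha(\beta^*)$ is largest, and let $Q'=\partial Q/\partial\xi_{\beta^*}$. For every $\gamma\le\alpha-\beta^*$, all variables of $D^\gamma Q$ have cone size at most $\cone(\alpha)$. Moreover,
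\[
D^{\alpha-\beta^*}Q=Q'\xi_\alpha+Q'',
\]
where all variables of $Q'$ and $Q''$ have cone size less than $\cone(\alpha)$.
\end{lemma}

\begin{proof}
If $\alpha'\ne\alpha$ and $w_\alpha(\alpha')\le w_\alpha(\alpha)$, then
\[
\frac{\cone(\alpha')}{\cone(\alpha)}=\prod_l\Bigl(1+\frac{\alpha'_l-\alpha_l}{\alpha_l+1}\Bigr)<\exp\bigl(w_\alpha(\alpha')-w_\alpha(\alpha)\bigr)\le1.
\]
Every variable of $D^\gamma Q$ has the form $\xi_{\beta+\gamma'}$, where $\xi_\beta$ occurs in $Q$ and $\gamma'\le\gamma$. Its weight is at most $w_\alpha(\beta^*)+w_\alpha(\alpha-\beta^*)=w_\alpha(\alpha)$. So it is either $\xi_\alpha$ or has smaller cone size.

Comparing weights shows that $\beta+\gamma'=\alpha$ forces $\gamma'=\alpha-\beta^*$, and then $\beta=\beta^*$. Thus $\xi_\alpha$ arises exactly when all the derivations act on the factor $\xi_{\beta^*}$ of a monomial. Since $Q$ is multilinear, these terms add up to $Q'\xi_\alpha$, and $Q'$ does not contain $\xi_\alpha$.
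\end{proof}

Call $\alpha$ \emph{free} if $\cone(\alpha)<\Lambda$, and a \emph{border index} if $\Lambda\le\cone(\alpha)<2\Lambda$. For a border index $\alpha$, there are at least $2^\Lambda>|Y|$ multilinear monomials in the variables $\xi_\beta$ with $\beta\le\alpha$. So some nonzero multilinear polynomial $Q^0_\alpha$ in these variables vanishes on $Y$. As long as $Q^k_\alpha$ is not constant, let $Q^{k+1}_\alpha$ be its derivative $Q'$ from Lemma~\ref{lem:cone}. This sequence has at most $2\Lambda$ members and ends with a nonzero constant. We make all choices by a fixed rule, so that they depend only on $Y$.

For $y\in Y$, let $k=k_\alpha(y)$ be the least index with $Q^{k+1}_\alpha(y)\ne0$. Then $Q^k_\alpha(y)=0$. Applying Lemma~\ref{lem:cone} to $Q^k_\alpha$ gives a polynomial
\[
R^y_\alpha=D^{\alpha-\beta^*}Q^k_\alpha=Q^{k+1}_\alpha\xi_\alpha+Q''.
\]

If $R^y_\alpha(y)\ne0$ for some border index, we set $\Dec(u,y)=0$. Otherwise, we go through the border indices in order of increasing cone size, solve $R^y_\alpha=0$ for $\xi_\alpha$, and substitute the earlier solutions. This expresses $\xi_\alpha$ as a rational function $\Psi_\alpha$ of the free variables. By induction, $\Psi_\alpha$ is defined at $y$ and has the value $y_\alpha$ there. For free $\beta$ we put $\Psi_\beta=\xi_\beta$. The derivations
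\[
\nabla_l=\sum_{\beta\text{ free}}\Psi_{\beta+\mathbf e_l}\frac{\partial}{\partial\xi_\beta}
\]
act on the ring of rational functions in the free variables that are defined at $y$. We set
\[
\Dec(u,y)(x)=\sum_{i=0}^d\frac1{i!}\Bigl[\Bigl(\sum_l(x_l-u_l)\nabla_l\Bigr)^i\xi_0\Bigr](y),
\]
where the derivations treat $x$ as a constant. This is a polynomial of degree at most $d$.

\begin{lemma}\label{lem:ode}
Let $y\in Y$, and let $p=(p_\alpha)$ be polynomials of degree at most $d$ that obey~\eqref{eq:chain} for a direction $v$. Suppose that $p(0)=y$ and that $R^y_\alpha(p(z))$ is the zero polynomial for every border index $\alpha$. Then $p_0(z)=\Dec(u,y)(u+zv)$.
\end{lemma}

\begin{proof}
Setting $z=0$ gives $R^y_\alpha(y)=0$, so the second case of the definition applies. The polynomial $Q^{k+1}_\alpha(p(z))$ does not vanish at $z=0$. Hence induction on the cone size gives $p_\alpha(z)=\Psi_\alpha(p(z))$ for every border index. By~\eqref{eq:chain}, we have $p'_\beta=\sum_lv_l\Psi_{\beta+\mathbf e_l}(p)$ for every free $\beta$. It follows that the $i$-th derivative of $p_0$ at $0$ is $[(\sum_lv_l\nabla_l)^i\xi_0](y)$. The claim is now Taylor's formula, which holds because $d<q$.
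\end{proof}

We return to all $r$ unknowns. A value $\tau\in\F$ is \emph{irregular} for a line label $p$ if one of the polynomials $Q^k_{\rho,\alpha}(p_\rho(z))$ is nonzero but vanishes at $\tau$. The number of irregular values is at most
\[
r\cdot\max_\rho|\mathcal A_\rho|\cdot2\Lambda\cdot2\Lambda d\le2^{b+o(b)}\le\theta q.
\]

A \emph{move} is a possible step from $(u,v)$ to $(u',v')$, with its values $g,g',\tau$, together with a line label $p$. We write $y=p(\tau)$. The move is \emph{bad} if $p$ is valid for $(u',v')$, the value $\tau$ is not irregular for $p$, every $y_\rho$ lies in $Y_\rho$, and $(u,y)$ is not explained. Each move has three \emph{nodes}, and one \emph{digit} at each of them:
\[
\text{the tail }(u,v,y)\text{ with digit }g,\quad
\text{the middle }(u,v',y)\text{ with digit }g',\quad
\text{the head }(u',v',p)\text{ with digit }\tau.
\]
Nodes of different kinds are regarded as distinct. A node is \emph{thin} in a set of moves if it belongs to at least one of them, and their digits at this node cover less than a $\theta$ fraction of the possible values.

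\begin{lemma}\label{lem:thin}
Every nonempty set of bad moves has a thin node.
\end{lemma}

\begin{proof}
Suppose that a set $\mathcal S$ has no thin node. The \emph{class} of a move is the list of all numbers $k_{\rho,\alpha}(y_\rho)$. Moves with a common tail or middle have the same $y$, and so the same class. Moves with a common head have the same class because their values $\tau$ are not irregular. Hence we may restrict $\mathcal S$ to one class without creating a thin node. The polynomials $R^{y_\rho}_\alpha$ are then the same for all moves in $\mathcal S$.

\emph{There are many directions through each point.} Fix a pair $(u,y)$ that occurs in $\mathcal S$. Let $V$ be the set of all $v$ for which $(u,v,y)$ is a tail, and $V'$ the set of all $v'$ for which $(u,v',y)$ is a middle. Each vertex in one of these sets has at least $\theta\Delta$ edges to the other. So there are at least $\theta\Delta\sqrt{|V||V'|}$ edges between them. Proposition~\ref{prop:facts}(b) gives $\sqrt{|V||V'|}\ge\theta q^M/2$, and therefore
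\begin{equation}\label{eq:dense}
|V'|/q^M\ge\theta^2/4>4d/q.
\end{equation}

\emph{Relations can be differentiated.} Fix $\rho$. Call a polynomial $Q$ of degree at most $2\Lambda$ a \emph{relation} if $Q(y_\rho)=0$ for every move in $\mathcal S$. If $Q$ is a relation and $p$ is the line label of a move in $\mathcal S$, then $Q(p_\rho(z))$ has at least $\theta q>2\Lambda d$ roots, since the head is not thin. So $Q(p_\rho(z))$ is the zero polynomial.

Suppose in addition that all variables of $Q$ have cone size less than $2\Lambda$. Differentiating at $z=\tau$ and using~\eqref{eq:chain}, we get
\[
\sum_{l\in X_\rho}v'_l\,(D_lQ)(y_\rho)=0
\]
for every move in $\mathcal S$. For fixed $(u,y)$, this linear form vanishes on $V'$. By~\eqref{eq:dense} it is zero. Hence every $D_lQ$ with $l\in X_\rho$ is again a relation.

\emph{Decoding.} For each border index $\alpha$, the polynomial $Q^k_{\rho,\alpha}$ selected by the class is a relation. By Lemma~\ref{lem:cone} we may differentiate it repeatedly, and so $R^{y_\rho}_\alpha$ is a relation. It therefore vanishes identically along every line label in $\mathcal S$. Lemma~\ref{lem:ode}, applied to $p_\rho(\tau+z)$, shows that every move satisfies
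\[
p_{\rho,0}(\tau+z)=\Dec_\rho(u,y_\rho)(u+zv')\qquad\text{for all }\rho.
\]
Recall that $p$ is valid and that $u=u'+\tau v'$. So the polynomials decoded from $(u,y)$ satisfy every equation at $u+v'$, for each $v'\in V'$. By~\eqref{eq:dense} and Proposition~\ref{prop:facts}(a), they form a solution. Thus $(u,y)$ is explained, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Start with the set of all bad moves. Repeatedly choose a thin node, \emph{mark} the digits of the remaining moves at this node, and delete these moves. By Lemma~\ref{lem:thin}, all moves are eventually deleted. So at each node less than a $\theta$ fraction of the digits is marked, and every bad move has a marked digit at one of its nodes.

If step $j$ passes and is not explained, then one of the following occurs.
\begin{enumerate}
\item The digit $g_j$ is marked at the tail $(u_j,v_j,y^j)$.
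\item The value $\tau_j$ is irregular for $p^j$.
\item The digit $\tau_j$ is marked at the head $(u_{j+1},v_{j+1},p^j)$.
\item The digit $g'_j$ is marked at the middle $(u_j,v_{j+1},p^j(\tau_j))$.
\end{enumerate}
When the walk is generated forwards, the tail is known before $g_j$ is drawn. When it is generated backwards, the head is known before $\tau_j$ is drawn, and the middle before $g'_j$ is drawn. So Observation~\ref{obs:seq} applies to each of the four kinds of event, with $p=\theta$. One kind must occur at least $\delta t/4$ times, which has probability at most $4\cdot2^t\theta^{\delta t/4}$.
\end{proof}

\section{A Sorting Test for Short Labels}\label{sec:sort}

We now describe the last phase of our protocol. There are $T$ \emph{items}, where $Tb=\Theta(\lambda)$ and $b\to\infty$, and there is a set of $\lambda^{o(1)}$ possible labels. Each item has a \emph{type} and a \emph{claim}. Both are predicates on labels that the verifier knows. There are $\lambda^{o(1)}$ possible types, and a claim is described by $\mathcal O(b)$ bits.

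The coins used before the test form two independent blocks $R$ and $K$. The types, and all messages that prover $\PP_1$ has received, depend on $R$ alone. The claims, and the messages received by $\PP_2$ and $\PP_3$, may depend on both blocks. We want to verify that the items have labels which satisfy their types and claims and which do not depend on $K$. A label may be much longer than $b$ bits, so we cannot ask for the labels.

\subsection{Test}

\begin{enumerate}
\item For each type and label, $\PP_1$ sends a number. These numbers must add up to $T$. They describe a sorted list of $T$ \emph{boxes}, each with a type and a label. Every item $e$ has $b$ \emph{tokens} $(e,1),\dots,(e,b)$, and every box has $b$ \emph{slots}. Let $I$ be the set of tokens, $J$ the set of slots, and $N=|I|=|J|=Tb$.
\item The verifier sends $\PP_1$ a uniform subset $U\subseteq J$, and $\PP_1$ answers with a subset $S\subseteq I$.
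\item The numbers from Step~1 are sent to $\PP_3$, who assigns a claim to every box. The verifier checks that the label of each box satisfies the type and the claim of that box. The \emph{color} of a token or slot is the pair formed by the type and the claim of its item or box. Let $I_\kappa$ and $J_\kappa$ be the sets of tokens and slots of color $\kappa$. The verifier checks that $|I_\kappa|=|J_\kappa|$ and $|S\cap I_\kappa|=|U\cap J_\kappa|$ for all $\kappa$.
\item The claims and all messages of Steps~1--3 are sent to $\PP_1$ and $\PP_2$. Then the colors are treated one after another. For color $\kappa$, the verifier sends $\PP_3$ a uniform string $X_\kappa\in\{0,1\}^{I_\kappa}$ and receives a string $Y_\kappa\in\{0,1\}^{J_\kappa}$. It sends the bits of $Y_\kappa$ in $U$ to $\PP_1$, who must return the bits of $X_\kappa$ in $S$. It sends the other bits of $Y_\kappa$ to $\PP_2$, who must return the other bits of $X_\kappa$.
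\end{enumerate}

The cost is $\mathcal O(\lambda)$. Suppose that all provers know the types, and know labels that depend only on $R$ and satisfy all types and claims. They sort the items by type and label, breaking ties by index. This gives a bijection between items and boxes, and hence between tokens and slots. If they transfer all sets, claims and strings along this bijection, the verifier always accepts.

\subsection{Analysis}

\begin{theorem}\label{thm:sort}
Suppose that the sorting test accepts with substantial probability. Then there are labels $a_e(R)$ such that, with substantial probability over $(R,K)$, the label $a_e(R)$ satisfies the type and the claim of $e$ for at least $T/2$ items $e$.
\end{theorem}

Choose a positive $\gamma=o(1)$ such that the test accepts with probability at least $3\cdot2^{-\gamma N}$. Call $K$ \emph{good for} $R$ if the test accepts with probability at least $2^{-\gamma N}$ given $(R,K)$. With probability at least $2^{-\gamma N}$ over $R$, at least a $2^{-\gamma N}$ fraction of all $K$ is good. It suffices to find labels for each such $R$, so we fix one. All $o(\cdot)$ terms below are uniform in $R$ and $K$.

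Fixing $R$ fixes the boxes and the map $\sigma\colon U\mapsto S$ of Step~2. Fixing $K$ as well fixes the colors and the map $X\mapsto Y$ of Step~4, where $Y_\kappa$ depends only on $X_\kappa$ and on the strings of earlier colors. For two sets of tokens or two sets of slots, let $\dist$ be the size of their symmetric difference, and let $\dist_\kappa$ count only its elements of color $\kappa$. We write $(x)^+=\max\{x,0\}$.

\begin{lemma}\label{lem:drc}
For every good $K$ there is a family $\mathcal U_K$ of subsets of $J$, of density $2^{-o(N)}$, such that all $U,U'\in\mathcal U_K$ satisfy
\begin{align}
\sum_\kappa\bigl(\dist_\kappa(\sigma(U),\sigma(U'))-\dist_\kappa(U,U')\bigr)^+&=o(N),\label{eq:lip}\\
\dist(\sigma(U),I\setminus\sigma(U'))&\le\dist(U,J\setminus U')+o(N).\label{eq:odd}
\end{align}
\end{lemma}

\begin{proof}
Call $U$ and $X$ \emph{adjacent} if the test accepts with these coins. At least a $2^{-\gamma N}$ fraction of all pairs is adjacent. Let $k=\lceil\gamma^{-1/2}\rceil$, choose $k$ independent uniform strings $X$, and consider the family of their common neighbors. By convexity, its expected size is at least $2^{N-k\gamma N}$.

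Call a pair $(U,U')$ \emph{poor} if fewer than $2^{N-2N/k}$ strings are adjacent to both sets. The expected number of poor pairs in the family is at most $2^{2N}2^{-2N}=1$. Deleting one member of each poor pair, we obtain, for some choice of the strings, a family $\mathcal U_K$ of size at least $2^{N-k\gamma N}-1$ with no poor pair.

Let $U,U'\in\mathcal U_K$, $S=\sigma(U)$ and $S'=\sigma(U')$. We count the strings $X$ adjacent to both, color by color. Fix the strings of the colors before $\kappa$, which also fixes the answers of $\PP_3$ for these colors. Since $\PP_1$ answers correctly in both runs, the bits of $X_\kappa$ in $S\cup S'$ are a function of the bits of $Y_\kappa$ in $U\cup U'$. So $X_\kappa$ has at most $2^{|I_\kappa|-m_\kappa}$ possible values, where
\[
m_\kappa=\bigl(|(S\cup S')\cap I_\kappa|-|(U\cup U')\cap J_\kappa|\bigr)^+.
\]
As the pair is not poor, $\sum_\kappa m_\kappa\le2N/k=o(N)$. The size checks of Step~3 give
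\[
2m_\kappa=\bigl(\dist_\kappa(S,S')-\dist_\kappa(U,U')\bigr)^+,
\]
which proves~\eqref{eq:lip}. For~\eqref{eq:odd}, replace $U'$ and $S'$ by their complements and use the answers of $\PP_2$ in the second run.
\end{proof}

For $V\subseteq J$, let $G_K(V)=\sigma(U)$, where $U$ is a member of $\mathcal U_K$ nearest to $V$. By Proposition~\ref{prop:facts}(c), the expected distance between a uniform $V$ and this $U$ is $o(N)$.

For a token $i$, we regard membership of $i$ in $G_K(V)$ as a function $G_{K,i}\colon\{-1,1\}^J\to\{-1,1\}$. The squares of its Fourier coefficients form a probability distribution $\mu_{K,i}$ on the subsets $A\subseteq J$.

\begin{lemma}\label{lem:fourier}
Let $K$ be good, and draw $A_i$ from $\mu_{K,i}$ for each token $i$. In expectation, only $o(N)$ of the sets $A_i$ are empty or contain a slot whose color differs from that of $i$.
\end{lemma}

\begin{proof}
Let $V$ be uniform. By~\eqref{eq:odd}, the expected distance between $G_K(V)$ and the complement of $G_K(J\setminus V)$ is $o(N)$. The contribution of token $i$ to this expectation is
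\[
\Pr[G_{K,i}(V)=G_{K,i}(J\setminus V)]=\Pr[\,|A_i|\text{ is even}\,]\ge\Pr[A_i=\emptyset].
\]

Next, let $\mathcal C$ be a uniform set of colors, and obtain $V'$ from $V$ by resampling all slots whose color is not in $\mathcal C$. By~\eqref{eq:lip}, the sets $G_K(V)$ and $G_K(V')$ differ in an expected $o(N)$ tokens with color in $\mathcal C$. For fixed $\mathcal C$, we have
\[
\Pr[G_{K,i}(V)\ne G_{K,i}(V')]=\tfrac12\Pr[A_i\text{ contains a slot with color outside }\mathcal C].
\]
If a slot and a token have different colors, then with probability $1/4$ the set $\mathcal C$ contains the color of the token and not that of the slot. So the expected number of tokens $i$ for which $A_i$ contains a slot of another color is at most $8\cdot o(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sort}]
Let $\rho=2^{-o(N)}$ be a lower bound on the densities of the families $\mathcal U_K$. For two independent uniform good values of $K$, the intersection of their families has expected density at least $\rho^2$, by convexity. Hence there is a good $K^*$ such that $\mathcal U_K\cap\mathcal U_{K^*}$ has density at least $\rho^2/2$ for at least a $\rho^2/2$ fraction of the good $K$. Call these values $K$ \emph{close}.

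Let $K$ be close, and let $U$ be a member of the intersection nearest to a uniform $V$. By~\eqref{eq:lip} and Proposition~\ref{prop:facts}(c), both $G_K(V)$ and $G_{K^*}(V)$ are at expected distance $o(N)$ from $\sigma(U)$. So $\sum_i\Pr[G_{K,i}\ne G_{K^*,i}]=o(N)$. By Parseval's identity and the Cauchy--Schwarz inequality, the total variation distance between $\mu_{K,i}$ and $\mu_{K^*,i}$ is at most
\[
\|G_{K,i}-G_{K^*,i}\|_2=2\sqrt{\Pr[G_{K,i}\ne G_{K^*,i}]}.
\]
These distances therefore add up to $o(N)$.

For each token $i$, draw $A_i$ from $\mu_{K^*,i}$, and let $s_i$ be a slot in $A_i$, or any slot if $A_i$ is empty. This does not depend on $K$. By Lemma~\ref{lem:fourier}, for every close $K$ the expected number of tokens $i$ whose color differs from that of $s_i$ is $o(N)$. So we can fix the slots $s_i$ such that this number is at most $N/2$ for at least half of the close $K$.

For each of these $K$ there is a $j\le b$ such that at least $T/2$ tokens $(e,j)$ have the same color as their slots. Fix the most frequent $j$, and let $a_e$ be the label of the box that contains $s_{(e,j)}$. If the two colors agree, then this box has the type and the claim of $e$, and its label satisfies both by Step~3. The conclusion thus holds for at least a $2^{-\gamma N}\rho^2/(4b)$ fraction of all $K$.
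\end{proof}

\section{The Three-Prover Protocol}\label{sec:protocol}

In this section we prove Theorem~\ref{thm:main}. We first recall how to turn a formula into an identity system, with the parameters of Sect.~\ref{sec:walk}.

\begin{lemma}\label{lem:arith}
Let $\Phi$ be a 3-CNF formula with $2^{\mathcal O(B)}$ variables, which are partitioned into blocks $V_0,V_1,\dots,V_k$ with $k\le2$. In time $2^{\mathcal O(B)}$ one can compute an identity system whose unknowns include $f_1,\dots,f_k$, with the following properties.
\begin{itemize}
\item[(a)] Every satisfying assignment gives a solution in which $f_m$ depends only on the values assigned to $V_m$, for $1\le m\le k$.
\item[(b)] From each $f_m$ one can read off an assignment to $V_m$. For every solution, these $k$ assignments extend to a satisfying assignment.
\end{itemize}
The encoding in (a) and the reading in (b) do not depend on the clauses of $\Phi$.
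\end{lemma}

\begin{proof}
Take $\mathbb H\subseteq\F$ of size $2^b$. After padding $V_0$, we identify the variables with $\mathbb H^\nu$, where $\nu=\mathcal O(B/b)$. Let $M=3\nu$ and $d=9\nu2^b$, and write $x=(x^1,x^2,x^3)$ with $x^i\in\F^\nu$. The \emph{extension} of a function on a power of $\mathbb H$ is its interpolating polynomial of degree less than $2^b$ in each variable.

Let $\chi_m$ be the extension of the indicator function of $V_m$. For $s\in\{0,1\}^3$, let $\psi_s$ be the extension of the indicator function of the triples $(i_1,i_2,i_3)$ for which $\Phi$ has the clause ``variable $i_1$ is $s_1$, or variable $i_2$ is $s_2$, or variable $i_3$ is $s_3$''. Let $Z(z)=\prod_{a\in\mathbb H}(z-a)$.

The unknowns are $f_0(x^1),\dots,f_k(x^1)$, two polynomials $A_2(x^2)$ and $A_3(x^3)$, and $\mathcal O(M)$ polynomials $h_{i,l}(x)$ and $h_{s,l}(x)$. With the abbreviation $A_1=\sum_m\chi_mf_m$, the equations are
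\begin{align*}
A_1(x^1)-A_i(x^i)&=\sum_{l=1}^\nu(x^1_l-x^i_l)\,h_{i,l}(x)&&(i=2,3),\\
\psi_s(x)\prod_{i=1}^3\bigl(A_i(x^i)-s_i\bigr)&=\sum_{l=1}^MZ(x_l)\,h_{s,l}(x)&&(s\in\{0,1\}^3).
\end{align*}
They have degree at most $4d$ when the unknowns have degree at most $d$.

For (a), let $f_m$ be the extension of the function that equals the assignment on $V_m$ and is zero elsewhere. Let $A_2$ and $A_3$ be copies of $A_1$. The left-hand sides have degree at most $d$, and they vanish for $x^1=x^i$ and on $\mathbb H^M$, respectively. Polynomial division gives the remaining unknowns.

For (b), read a variable of $V_m$ as $1$ if $f_m$ equals $1$ there, and as $0$ otherwise. The first equations show that $A_1,A_2,A_3$ are the same polynomial. The others show that every clause has a variable at which this polynomial takes the required value.
\end{proof}

\subsection{Protocol}

Let $b_0=\lambda$ and $T_0=1$. For $\ell=1,2,3$, \emph{level} $\ell$ uses the test of Sect.~\ref{sec:walk} with $B=b_{\ell-1}$. Accordingly, we set
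\[
b_\ell=\lceil\log^3b_{\ell-1}\rceil,\qquad t_\ell=\lceil b_{\ell-1}/b_\ell\rceil,\qquad T_\ell=t_\ell T_{\ell-1}.
\]
Then $b_\ell\to\infty$ and $T_\ell b_\ell=\Theta(\lambda)$ for every $\ell$, and $b_3=o(\log\log\lambda)$.

Level $\ell$ has $T_\ell$ items. Each item $e$ will receive a 3-CNF formula $\Phi_e$ of size $2^{\mathcal O(b_\ell)}$. Its variables are auxiliary variables and the bits of a \emph{label}, which is divided into $\ell$ \emph{parts}. The sizes and positions of these blocks depend only on $n$ and $\ell$. A label \emph{satisfies} $\Phi_e$ if it extends to a satisfying assignment. The only item of level $0$ has the input formula and an empty label.

\medskip\noindent\textbf{Phase $\ell$, for $\ell=1,2,3$.}
The verifier goes through the items $i$ of level $\ell-1$ in a fixed order. For each of them it forms the identity system of $\Phi_i$, taking the parts of the label as $V_1,\dots,V_{\ell-1}$, and it draws a fresh walk. The steps $(i,j)$ of these walks are the items of level $\ell$.
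\begin{itemize}
\item Prover $\PP_1$ receives the first pair of the walk. For $j=1,\dots,t_\ell$, it receives a fresh seed, is asked for the hash of the point label $y^j$, and then receives $(g_j,\tau_j)$.
\item Prover $\PP_2$ receives the last pair of the walk. For $j=t_\ell,\dots,1$, it receives a fresh seed, is asked for the hash of the line label $p^j$, and then receives $(\tau_j,g'_j)$.
\end{itemize}
At the end of the phase, both provers receive its whole transcript. We write $W_\ell$ for the walks and $H_\ell$ for the seeds of this phase.

A label for $e=(i,j)$ is a pair of a point label and a line label, written in binary. For $m<\ell$, its part $m$ consists of the entries that belong to the unknown $f_m$. Part $\ell$ consists of all other entries. The formula $\Phi_e$ states that step $j$ passes with these labels, and that their hashes are the two answers given. The verifier can restrict the known polynomials of the identity system to the line in polynomial time. With these restrictions hard-wired, the condition has a circuit of size $2^{\mathcal O(b_\ell)}$, which we convert into $\Phi_e$.

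\medskip\noindent\textbf{Phase 4.}
Prover $\PP_3$ receives $W_1,W_2,W_3$. Then the following is done for $m=1,2,3$. For one item of level $3$ after another, $\PP_3$ receives a fresh seed and is asked for the hash of part $m$ of its label. After the last item, $\PP_3$ receives $H_m$. We write $K$ for the fresh seeds of this phase.

\medskip\noindent\textbf{Phase 5.}
The verifier runs the sorting test on the items of level $3$, with $R=(W_1,H_1,\dots,W_3,H_3)$, and accepts if the test accepts. The type of $e$ is $\Phi_e$. Its claim states that the three parts of the label have the hashes given in Phase~4. The numbers of labels and of types are $2^{2^{\mathcal O(b_3)}}=\lambda^{o(1)}$, as required.

\subsection{Analysis}

Phase $\ell\le3$ has cost $\mathcal O(T_{\ell-1}b_{\ell-1}+T_\ell b_\ell)=\mathcal O(\lambda)$. Phases~4 and~5 also have cost $\mathcal O(\lambda)$, and the verifier runs in polynomial time.

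\begin{lemma}\label{lem:complete}
If the input formula is satisfiable, then the provers can make the verifier accept with probability $1$.
\end{lemma}

\begin{proof}
The provers agree on a satisfying assignment. Suppose that, before Phase $\ell$, provers $\PP_1$ and $\PP_2$ share a satisfying assignment of $\Phi_i$ for each item $i$ of level $\ell-1$. They take the solution from Lemma~\ref{lem:arith}(a) and send the hashes of its honest labels. These labels satisfy the formulas of level $\ell$, and after the phase both provers know them.

Part $\ell$ of a label of level $\ell$ depends only on $W_1,\dots,W_\ell$ and $H_1,\dots,H_{\ell-1}$. For $m<\ell$, part $m$ depends only on $W_\ell$ and on part $m$ of the label of $i$. By induction, part $m$ does not depend on $H_m,\dots,H_3$. So $\PP_3$ knows each part when it is asked for the hash. After Phase~4 all provers know $R$, and they pass the sorting test.
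\end{proof}

For soundness, we fix a sequence of formulas and strategies for which the verifier accepts with substantial probability. We will recover labels that depend on the coins in the same way as the honest ones.

\begin{definition}
Level $\ell$ is \emph{solved} if its items have labels $a_e$ with the following two properties. Part $m$ of $a_e$ is a function of $W_1,\dots,W_\ell$ and $H_1,\dots,H_{m-1}$. With substantial probability, $a_e$ satisfies $\Phi_e$ for $\Omega(T_\ell)$ items $e$.
\end{definition}

\begin{lemma}\label{lem:base}
Level $3$ is solved.
\end{lemma}

\begin{proof}
Theorem~\ref{thm:sort} gives labels $a_e(R)$ that, with substantial probability, satisfy $\Phi_e$ and match all three hashes of $\PP_3$ for at least $T_3/2$ items. Apply Lemma~\ref{lem:hash} to this event and to the $3T_3$ answers of Phase~4. Apart from its own seeds, $\PP_3$ knows only the walks and $H_1,\dots,H_{m-1}$ when it is asked about part $m$. So the functions given by the lemma are labels of the required form.
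\end{proof}

\begin{lemma}\label{lem:step}
If level $\ell\ge1$ is solved, then so is level $\ell-1$.
\end{lemma}

\begin{proof}
Let $Z=(W_1,H_1,\dots,W_{\ell-1},H_{\ell-1})$. It determines all formulas of level $\ell-1$.

\emph{From hashes to strategies.} The labels $a_e$ of level $\ell$ do not depend on $H_\ell$. We apply Lemma~\ref{lem:hash} to the answers of $\PP_1$ in Phase $\ell$, and then to those of $\PP_2$. This fixes $H_\ell$, and gives point labels $\hat y^e$ and line labels $\hat p^e$. (Strings that encode no label are read as zero.) For fixed $Z$ and fixed walks of the items before $i$, the labels $\hat y^{(i,j)}$ form a forward strategy for the walk of $i$, and the labels $\hat p^{(i,j)}$ form a backward strategy.

Let $\Gamma$ be the set of items $e$ for which $(\hat y^e,\hat p^e)=a_e$ and the step passes with these labels. For some constant $\delta>0$, we have $|\Gamma|\ge\delta T_\ell$ with a substantial probability $\pi$ over $(Z,W_\ell)$.

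\emph{Removing the dependence on seeds.} Let $1\le m<\ell$. We modify the entries of $\hat y$ that belong to $f_m$, so that they no longer depend on $H_m,\dots,H_{\ell-1}$. Draw an independent copy of these seeds, keep all other coins, and let $\Gamma'$ be the resulting copy of $\Gamma$. By convexity, both sets have size at least $\delta T_\ell$ with probability at least $\pi^2$.

Conditioned on this event and on the other coins, $\Gamma$ and $\Gamma'$ are independent and identically distributed. So their intersection has expected size at least $\delta^2T_\ell$. Hence $|\Gamma\cap\Gamma'|\ge\delta^2T_\ell/2$ with probability at least $\pi^2\delta^2/2$. Fix a value of the copy for which this bound holds, and from now on compute the entries of $\hat y$ for $f_m$ with this value.

Part $m$ of $a_e$ does not depend on the resampled seeds. So the modification does not change $\hat y^e$ for $e\in\Gamma\cap\Gamma'$, and the new set $\Gamma$ contains this intersection. The modified labels still form forward strategies. We do this for $m=1,\dots,\ell-1$ in turn. Afterwards, for a smaller constant $\delta>0$, at least $\delta T_\ell$ steps still pass with substantial probability.

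\emph{Decoding.} For each item $i$ of level $\ell-1$, we condition on $Z$ and on the walks of the earlier items, and apply Theorem~\ref{thm:walk}. With conditional probability $1-2^{-\Omega(b_{\ell-1})}$, fewer than $\delta t_\ell/4$ steps of its walk pass without being explained. By Observation~\ref{obs:seq}, the probability that this fails for at least $\delta T_{\ell-1}/4$ items is $2^{-\Omega(\lambda)}$. So with substantial probability at least $\delta T_\ell/2$ steps are explained.

By averaging, we can fix an index $j$ and the walks $W_\ell$ such that, with substantial probability over $Z$, step $(i,j)$ is explained for at least $\delta T_{\ell-1}/2$ items $i$. We define part $m$ of $a_i$ as the assignment read from the polynomial $f_m$ decoded at step $(i,j)$. If this step is explained, then $a_i$ satisfies $\Phi_i$ by Lemma~\ref{lem:arith}(b).

The decoder for $f_m$ depends only on the possible values of the entries of $\hat y$ for $f_m$. It is applied to these entries and to a point of the fixed walk. So part $m$ of $a_i$ is a function of $W_1,\dots,W_{\ell-1}$ and $H_1,\dots,H_{m-1}$, as required.
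\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:base} and~\ref{lem:step}, a substantial acceptance probability implies that level $0$ is solved. This means that the input formula is satisfiable for all large $n$ in the sequence. So no sequence of unsatisfiable formulas is accepted with probability $2^{-o(\lambda)}$. Hence there is a constant $c>0$ such that every sufficiently large unsatisfiable formula is accepted with probability at most $2^{-c\lambda}$.

The verifier decides small formulas directly. For the others it runs the protocol $\lceil2/c\rceil$ times in sequence, and accepts if all runs accept. Conditioned on the earlier runs, the bound applies to each run, so the error is at most $n^{-2}$. Passing to fair bits at most doubles it. Completeness follows from Lemma~\ref{lem:complete}.
\end{proof}

\section{Hardness of Routing in Trees with Switches}\label{sec:routing}

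\begin{proof}[Proof of Theorem~\ref{thm:routing}]
We reduce from \textsc{3SAT} by means of Theorem~\ref{thm:main}. We may assume that each conversation alternates between questions and answers and ends with an answer. A \emph{run} consists of a value of the coins and the answers of all provers. There are polynomially many runs, so we can list the accepting ones.

For each prover, we build a rooted tree whose nodes are the prefixes of its conversations in accepting runs. The nodes that end with a question are the switches. We join the three roots to a new central node. For each accepting run we create a net, whose terminals are its three complete conversations. The instance has size $N\le n^{C}$ for a constant $C$.

The route of a net consists of the three paths from the center to its terminals. At each switch that it visits, it uses the edge to the parent and the edge to one child. So a set of nets is feasible if and only if it uses at most one child of each switch. Equivalently, all its runs are consistent with a single triple of strategies.

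Each value of the coins gives exactly one run consistent with a given triple. Hence the optimum equals $|\Omega|$ times the maximum acceptance probability. It is $|\Omega|$ for a satisfiable formula and at most $|\Omega|/n$ otherwise. The theorem follows for any $c<1/C$.
\end{proof}

The same instances give a lower bound for nonlinear programming, whose approximability was studied by Bellare and Rogaway~\cite{BR}.

\begin{corollary}
It is $\mathsf{NP}$-hard to approximate within some polynomial factor the maximum of a trilinear form with nonnegative coefficients over a product of three explicitly given polytopes.
\end{corollary}

\begin{proof}
Introduce a nonnegative variable for each node of the three trees, and set the roots to $1$. The children of a switch must add up to the value of the switch. The children of any other node must equal its value. The objective is the sum, over all nets, of the product of their three terminals. A linear function on one of these polytopes is maximized by choosing a best child at each switch, from the leaves upwards. So the maximum is attained at a triple of strategies, and it equals the optimum of the routing instance.
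\end{proof}

Thus three provers suffice for logarithmic cost and polynomially small error, and one prover does not unless $\mathsf P=\mathsf{NP}$. This leaves open the case of two provers, which corresponds to routing terminal pairs.

\end{document}
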